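\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\def\ER{Erd\H{o}s-R\'enyi\ }
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Un}{\operatorname{U}_n}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\SDP}{\mathsf{SDP}}
\newcommand{\LP}{\mathsf{LP}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\emb}{\mathsf{emb}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\hypersetup{colorlinks=true,linkcolor=blue}

\title{Semidefinite Certification Threshold for Matching \ER Graphs with Constant Average Degree}
\author{Claude}
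\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two independent \ER graphs with constant average degree $d$ can be aligned on at most a $2/d+o(1)$ fraction of their edges. We prove that every polynomial-size semidefinite relaxation of graph matching aligns a $1-O(d^{-1/2})$ fraction, even if its constraints depend arbitrarily on one of the two graphs. More generally, for each fixed $\rho\in(0,1)$, the smallest relaxation certifying that at most a $\rho$ fraction can be aligned has size $\exp\big(n^{(2+o_d(1))\log(1/\rho)/\log d}\big)$, and a Sherali--Adams linear program attains this size. Thus, for large $d$, certification has no analogue of Otter's threshold, above which correlation can be detected in polynomial time.
\end{abstract}

\section{Introduction}

This paper asks how hard it is to \emph{prove} that two sparse random graphs are uncorrelated. We begin with the model. Let $\Un$ be the set of unordered pairs from $[n]=\{1,\dots,n\}$, and view a graph on $[n]$ as a vector in $\{0,1\}^{\Un}$. Under the law $\Pb$, the graphs $A$ and $B$ are obtained from one parent $\mathcal G(n,\tfrac{\lambda}{n})$ by two independent rounds of edge subsampling with probability $s$, and then $B$ is relabeled at random. Under the law $\Qb$, they are independent samples of $\mathcal G(n,\tfrac dn)$, where $d=\lambda s$ is a constant.

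Feng \cite{Feng25}, completing \cite{DD23,MWXY21}, showed that the threshold for strong detection between $\Pb$ and $\Qb$ is $s=\min\{1/\sqrt\lambda,\sqrt\alpha\}$, where $\alpha\approx0.338$ is Otter's constant. The efficient test for $s>\sqrt\alpha$ compares small fluctuations of tree counts, and Feng asked whether detection can be made robust to adversarial edge corruptions. The most robust kind of test is a certificate, that is, a proof that the maximal overlap
\[
\OPT(A,B)=\max_{\pi\in\mathfrak S_n}\langle B,\pi(A)\rangle
\]
is small. It rules out a large overlap however the graphs were generated. For large $d$ there is a wide gap to exploit. Each graph has about $dn/2$ edges, and under $\Pb$ we have $\OPT\ge(s-o(1))dn/2$ with high probability. Under $\Qb$ we have $\OPT\le(1+o(1))n$ with high probability, because $\Qb(\OPT\ge j\mid A)\le n!\,2^{|E(A)|}(d/n)^j$.

The standard certificates come from convex relaxations. A \emph{semidefinite relaxation of size $r$} assigns to each graph $A$ an affine space $\mathcal A_A$ of symmetric $r\times r$ matrices and an affine map $X_A:\mathcal A_A\to\mathbb R^{\Un}$, such that
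\[
\mathcal C_A=\{X_A(W):W\in\mathcal A_A,\ W\succeq0\}
\]
contains $\pi(A)$ for every $\pi\in\mathfrak S_n$. Its value is
\[
\SDP(A,B)=\sup_{X\in\mathcal C_A}\langle B,X\rangle\ \ge\ \OPT(A,B)\,.
\]
We assume no symmetry and no bound on the coefficients, and the dependence on $A$ need not be efficiently computable.

One example is the following linear program of Sherali--Adams type. For $k\ge2$, its variables are probability measures $\mu_S$ on injections $\phi:S\to[n]$, one for each $S\subset[n]$ with $|S|\le k$. They must agree under restriction, so we may drop the subscript, and they must satisfy
\begin{equation}\label{eq-onto}
\sum_{j\in[n]}\mu\big(\phi(i)=a,\ \phi(j)=b\big)=\mu\big(\phi(i)=a\big)\qquad\text{for all }i,a,b\in[n]\,.
\end{equation}
Let $\LP_k(A,B)$ be the maximum of $\sum_{(i,j)\in E(A)}\mu(B_{\phi(i),\phi(j)}=1)$. Placing the variables on the diagonal of a matrix shows that this is a relaxation of size $n^{O(k)}$. We can now state the main result.

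\begin{thm}\label{MAIN-THM}
There are absolute constants $C$ and $d_0$ such that the following holds for all constants $d\ge d_0$ and $\delta\in(0,\tfrac12]$.
\begin{enumerate}
\item[(1)] For every semidefinite relaxation of size at most $\exp(n^{\delta+o(1)})$, with $\Qb$-probability $1-o(1)$,
\[
\SDP(A,B)\ge\Big(d^{-\frac{\delta}{2-2\delta}}-\frac{C}{\sqrt d}\Big)\frac{dn}{2}\,.
\]
\item[(2)] For $k=\lfloor n^\delta\rfloor$, with $\Qb$-probability $1-o(1)$,
\[
\LP_k(A,B)\le\Big(d^{-\frac{\delta}{2-\delta}}+\frac{C\log d}{d}\Big)\frac{dn}{2}\,.
\]
\end{enumerate}
\end{thm}

Both brackets equal $d^{-\delta/2}+O(1/\log d)$, uniformly in $\delta$. Solving $d^{-\delta/2}=\rho$ gives the threshold in the title.

\begin{corollary}\label{cor-threshold}
Fix $\rho,\epsilon\in(0,1)$, let $d$ be large enough, and put $\delta_*=2\log(1/\rho)/\log d$. Every semidefinite relaxation of size at most $\exp(n^{(1-\epsilon)\delta_*})$ has value above $\rho dn/2$ with $\Qb$-probability $1-o(1)$. Some linear relaxation of size at most $\exp(n^{(1+\epsilon)\delta_*})$ has value below $\rho dn/2$ with $\Qb$-probability $1-o(1)$.
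\end{corollary}

\begin{remark}\label{rmk-poly}
Taking $\delta$ small in Result~(1) shows that every relaxation of size $\exp(n^{o(1)})$ aligns a $1-O(d^{-1/2})$ fraction of the edges, while the true fraction is at most $2/d+o(1)$. For two independent random $\Delta$-regular graphs, with any fixed $\Delta\ge3$, our proof gives the fraction $1-o(1)$. Also, the sum-of-squares relaxation of degree $2k$ has size $n^{O(k)}$ and is at least as tight as $\LP_k$. Hence the least degree at which it certifies the fraction $\rho$ is $n^{(1+o_d(1))\delta_*}$.
\end{remark}

\begin{remark}
Editing one edge of $A$ or $B$ changes $\LP_k$ by at most one; for $B$ this follows from \eqref{eq-onto}. Fix any $s>0$ and $\epsilon<s/2$, and let an adversary edit $\epsilon dn/2$ edges under either hypothesis. For large $d$, Result~(2) gives strong detection against this adversary in time $\exp(n^{O_{s,\epsilon}(1/\log d)})$, on both sides of Otter's threshold.
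\end{remark}

\subsection{Backgrounds and related works}

Computing $\OPT$ is a quadratic assignment problem, which is hard to approximate in the worst case \cite{MMS10}. For sparse correlated \ER graphs, the known polynomial-time algorithms are governed by Otter's constant. When $s>\sqrt\alpha$ they detect correlation \cite{MWXY21} and, for large $d$, recover a positive fraction of the hidden matching \cite{GMS22,MWXY23}. When $s<\sqrt\alpha$, lower bounds for low-degree polynomials \cite{DDL23} give evidence of hardness. We explain below how Theorem~\ref{MAIN-THM} relates to this picture and to earlier work on relaxations.

\begin{itemize}
\item {\bf Detection-certification gap.} Fix $s\in(\sqrt\alpha,1)$ and let $d$ be large. Then detection and partial recovery take polynomial time. Nevertheless, on independent graphs no relaxation of size $\exp(n^{o(1)})$ excludes the overlap $sdn/2$ that is present under $\Pb$. The law $\Pb$ cannot be used to prove this, since it is easy to detect. A different planted law is needed.

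\item {\bf Comparison to earlier lower bounds.} O'Donnell, Wright, Wu and Zhou \cite{OWWZ14} constructed graphs that sum-of-squares of linear degree cannot prove non-isomorphic, although at most a $1-10^{-14}$ fraction of their edges can be aligned. Our gap is $1-\epsilon$ against $\epsilon$, it holds for typical graphs and all relaxations, and it comes with a matching upper bound. Sum-of-squares lower bounds for random graphs of constant average degree have been difficult to obtain; see \cite{KPX24} for independent sets at a fixed level of the hierarchy.

\item {\bf Ideas in the lower bound.} We first make both graphs regular, which costs an $O(d^{-1/2})$ fraction of the edges. We then plant a slightly perturbed copy of one regular graph. Counts of subgraphs with leaves carry no additional information in a regular graph, and this removes Otter's constant. The use of a rigid regular structure to hide a planted solution goes back to \cite{BBKMW21}, for colorings. The restriction to graphs without small dense subgraphs is from \cite{DDL23}; we implement it by a rank argument.

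To pass from polynomials to relaxations, we approximate dual solutions by squares of low degree. This strategy is due to Lee, Raghavendra and Steurer \cite{LRS15}; see \cite{HKP17} for its role in planted problems. Kothari and Lin \cite{KL26} applied noise to the semidefinite factor and obtained exponential lower bounds for constraint satisfaction; see also \cite{BI26,OAI26}. We do not claim this principle as new. We need a version for a non-product measure, with vanishing noise and only logarithmic losses, and we prove it in full.

\item {\bf Ideas in the upper bound.} We compare distances between a few sampled vertices, in the spirit of seeded matching \cite{MX20}. Walks are counted by an entropy argument modeled on \cite{AHL02}. Sherali--Adams programs of subexponential size were shown to be powerful for other problems in \cite{OS19,HST20}.
\end{itemize}

\subsection{Future directions}

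Our results leave three natural questions.

\underline{The exact curve.} The two bounds in Theorem~\ref{MAIN-THM} agree to leading order when the certified fraction is a constant. For fixed $\delta$ they give different powers of $d$. We expect the power in Result~(2) to be the correct one.

\underline{Other certificates.} The constraints of our relaxations may use $A$ freely, but $B$ enters only through the objective. Result~(1) does not cover constraints computed from both graphs, or general polynomial-time algorithms. It would be valuable to derive hardness of certification from a standard assumption.

\underline{Denser graphs.} We treat only constant $d$. The formula for $\delta_*$ suggests that much smaller certificates exist when $d=n^{\Omega(1)}$, and it would be interesting to find their optimal size.

\subsection{Notations}

We write $\mathfrak S_n$ for the symmetric group, $E(A)$ for the edge set of $A$, and $\pi(A)$ for the graph $A$ relabeled by $\pi$. The bracket $\langle\cdot,\cdot\rangle$ is the Euclidean inner product of vectors or matrices, and $|\cdot|$ is the corresponding norm (the Frobenius norm for matrices). For $X\in\mathbb R^{\Un}$ we put $|X|_1=\sum_e|X_e|$. For a function $f$ on a probability space with scalar, vector or matrix values, $\|f\|_p=(\Eb|f|^p)^{1/p}$. Operators act on such functions entry by entry, and matrix inequalities between functions hold pointwise. A path has distinct vertices. A walk is non-backtracking if it never reverses its previous step.

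Logarithms are natural. Asymptotic notation refers to $n\to\infty$ with $d$ and $\delta$ fixed, unless the expression involves only $d$; in particular, $o_d(1)$ tends to zero as $d\to\infty$. We always assume that $n$ is large.

\section{Proof of the main theorem}

Section~\ref{sec-reduction} reduces Result~(1) to two propositions, which are proved in Sections~\ref{sec-quiet} and~\ref{sec-majorant}. Result~(2) is proved in Section~\ref{sec-upper}.

\subsection{Reduction to regular graphs}\label{sec-reduction}

Fix an integer $\Delta\ge3$ such that $N=\Delta n$ is even. The elements of $[n]\times[\Delta]$ are called \emph{stubs}. Let $\Omega$ be the set of \emph{pairings}, that is, partitions of the stubs into pairs, and let $\nu$ be the uniform measure on $\Omega$. A pairing $\omega$ defines a $\Delta$-regular multigraph on $[n]$. Let $\mathsf G(\omega)\in\mathbb N^{\Un}$ record its edge multiplicities, with loops ignored.

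\begin{lemma}\label{lem-coupling}
Let $d\ge10$ and let $\Delta$ be the even integer in $(d-2,d]$. There is a coupling of $A\sim\mathcal G(n,\tfrac dn)$ and $\omega\sim\nu$ such that $|A-\mathsf G(\omega)|_1\le3n\sqrt d$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Let $A^*$ have $\Poi(d/n)$ edges between each pair of vertices and $\Poi(d/2n)$ loops at each vertex, all independent. It can be coupled with $A$ so that the expected number of differing edges is $O(1)$. Given its degrees $(d_i)$, the multigraph $A^*$ has the law induced by a uniform pairing of $\{(i,a):a\le d_i\}$. This set differs from $[n]\times[\Delta]$ in $\sum_i|d_i-\Delta|$ elements. The sum has mean at most $(\sqrt d+2+o(1))n$, and variance $O(n)$ by the Efron--Stein inequality.

We turn the first stub set into the second by three kinds of moves. The first renames a stub. The second deletes two prescribed stubs and, unless they were paired with each other, pairs their partners. By symmetry this takes a uniform pairing to a uniform pairing. The third inserts two stubs, using the same coupling in reverse. Each move reduces the symmetric difference by two and edits at most three edges. So with high probability there are at most $\frac32(\sqrt d+3)n\le3n\sqrt d$ edits in total.
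\end{proof}

Let $\mathcal P_k$ be the span of the functions $\mathbf 1\{S\subset\omega\}$, where $S$ is a set of at most $k$ disjoint pairs of stubs. We say that its elements have degree at most $k$. A product of elements of $\mathcal P_j$ and $\mathcal P_k$ lies in $\mathcal P_{j+k}$. Let $\mathcal V_k$ be the orthogonal complement of $\mathcal P_{k-1}$ in $\mathcal P_k\subset L^2(\nu)$, with $\mathcal V_0=\mathcal P_0$. The group $\mathfrak S_N$ permutes the stubs and preserves all these spaces. Define
\[
\mathcal L=\frac1{2N}\sum_\tau(I-\tau)\,,\qquad T_z=e^{-z\mathcal L}\,,
\]
where $\tau$ ranges over the transpositions of stubs. For $t\ge0$, the operator $T_t$ is the transition operator of the \emph{switching chain}, which applies each transposition at rate $1/(2N)$. The operator $\mathcal L$ is self-adjoint and commutes with $\mathfrak S_N$.

\begin{lemma}\label{lem-spectrum}
Every eigenvalue of $\mathcal L$ on $\mathcal V_k$ is at least $k\max\{\frac12,1-\frac{2k}N\}$.
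\end{lemma}

\begin{proof}
We use two standard facts about the irreducible representation of $\mathfrak S_N$ with shape $\zeta=(\zeta_1\ge\zeta_2\ge\cdots)$; see \cite{Sagan01,DS81}. It contains a nonzero vector fixed by $\mathfrak S_{\zeta_1}$. The sum of all transpositions acts on it as the scalar $\sum_a\sum_{b\le\zeta_a}(b-a)$, which is at most $\sum_a\binom{\zeta_a}2$.

Take an irreducible subspace of $\mathcal V_k$ with shape $\zeta$, and put $j=N-\zeta_1$. It contains a nonzero function that is invariant under all permutations of the stubs outside some set of $j$ stubs. This function depends only on the pairs inside that set, so its degree is at most $j/2$. Hence $j\ge2k$. The eigenvalue of $\mathcal L$ on the subspace is at least
\[
\frac1{2N}\sum_{a<b}\zeta_a\zeta_b\ge\frac1{2N}\max\Big\{\frac{Nj}2,\ j(N-j)\Big\}\,.
\]
The right side is nondecreasing in $j$, and at $j=2k$ it is the claimed bound.
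\end{proof}

We now define the planted law. Let $\mathfrak G\subset\mathfrak S_N$ be the group of permutations that relabel the vertices and permute the stubs at each vertex. For $\omega\in\Omega$ and $u>0$, apply a uniform element of $\mathfrak G$ to $\omega$ and then run the switching chain for time $u$. Let $\nu_{\omega,u}$ be the law of the outcome. The first proposition says that polynomials can hardly tell this law from $\nu$, even when they are allowed to depend on $\omega$.

\begin{proposition}\label{prop-quiet}
Fix $\delta\in(0,1)$ and $u>\frac{\delta}{2-2\delta}\log\Delta$, and let $D\le n^{\delta+o(1)}$. With $\nu$-probability $1-o(1)$, the pairing $\omega$ satisfies
\begin{equation}\label{eq-quiet}
\big|\Eb_{\nu_{\omega,u}}f\big|\le\log n\cdot\|f\|_2\qquad\text{for all }f\in\mathcal P_D\,.
\end{equation}
\end{proposition}

The second proposition replaces a semidefinite program by a polynomial.

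\begin{proposition}\label{prop-majorant}
Let $N\le r\le e^N$ and $t=1/\log N$. Let $\mathcal A$ be an affine space of symmetric matrices of size at most $r$, such that $\mathcal W=\{W\in\mathcal A:W\succeq0\}$ is compact and contains a nonzero matrix. Let $\mathcal C\subset[0,1]^{\Un}$ be an affine image of $\mathcal W$, and put $\val(\omega)=\max_{X\in\mathcal C}\langle\mathsf G(\omega),X\rangle$. Then there is a function $f$ of degree $O(\log r\cdot\log^{11}N)$ such that
\[
\|f-T_t\val\|_2\le1\qquad\text{and}\qquad f(\omega)\ge\langle(T_t\mathsf G)(\omega),X\rangle\quad\text{for all }\omega\in\Omega,\ X\in\mathcal C\,.
\]
\end{proposition}

\begin{proof}[Proof of Result~(1) assuming Propositions~\ref{prop-quiet} and~\ref{prop-majorant}]
Add to the relaxation the constraints $0\le X_e\le1$ for $e\in\Un$. Add also an upper bound on $\tr W$ that is large enough to keep a preimage of each $\pi(A)$. These inequalities take at most $n^2$ extra diagonal entries and can only lower the value. So we may assume that Proposition~\ref{prop-majorant} applies to each $\mathcal C_A$, with $\log r\le n^{\delta+o(1)}$.

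Take $\Delta$ as in Lemma~\ref{lem-coupling}, and let $(A,\omega_A)$ and $(B,\omega_B)$ be independent copies of that coupling. Define $u$ by $e^{-u}=(1-\frac1d)d^{-\delta/(2-2\delta)}$. Then Proposition~\ref{prop-quiet} applies, with $D$ the degree bound of Proposition~\ref{prop-majorant}. Hence, with high probability, $\omega_A$ satisfies \eqref{eq-quiet} and
\begin{equation}\label{eq-common}
\langle\mathsf G(\omega_A),A\rangle\ge|E(A)|-|A-\mathsf G(\omega_A)|_1\ge\tfrac{dn}2-4n\sqrt d\,.
\end{equation}
Fix such a pair $(A,\omega_A)$. Let $\val$ and $f$ be given by Proposition~\ref{prop-majorant} for $\mathcal C_A$, and put $m=\Eb_\nu\val$.

A transposition replaces at most two edges, so it changes $\val$ by at most $2$. By Lemma~\ref{lem-spectrum},
\begin{equation}\label{eq-variance}
\|\val-m\|_2^2\le2\,\Eb_\nu[\val\cdot\mathcal L\val]=\frac1{2N}\sum_\tau\|\tau\val-\val\|_2^2\le N\,.
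\end{equation}
Thus $\|f-m\|_2\le1+\sqrt N$, and \eqref{eq-quiet} gives $\Eb_{\nu_{\omega_A,u}}f\le m+o(n)$.

We next bound the same expectation from below. Let $\pi$ be the relabeling of the vertices used in sampling from $\nu_{\omega_A,u}$, and take $X=\pi(A)$ in Proposition~\ref{prop-majorant}. Fewer than $2N$ transpositions touch a given pair of stubs. So the pair survives the switching chain for time $u+t$ with probability at least $e^{-u-t}$, and therefore
\[
\Eb_{\nu_{\omega_A,u}}f\ge e^{-u-t}\langle\mathsf G(\omega_A),A\rangle\,.
\]
Since $t=o(1)$, we obtain $m\ge e^{-u}\langle\mathsf G(\omega_A),A\rangle-o(n)$.

Finally, $\omega_B$ is independent of $(A,\omega_A)$. By \eqref{eq-variance} and Chebyshev's inequality, with high probability
\begin{equation}\label{eq-regular}
\val(\omega_B)\ge e^{-u}\langle\mathsf G(\omega_A),A\rangle-o(n)\,.
\end{equation}
We also have $\SDP(A,B)\ge\val(\omega_B)-|B-\mathsf G(\omega_B)|_1$. Result~(1) now follows from \eqref{eq-common} and Lemma~\ref{lem-coupling}.
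\end{proof}

For the statement on regular graphs in Remark~\ref{rmk-poly}, take $A=\mathsf G(\omega_A)$ and $B=\mathsf G(\omega_B)$, and condition on both multigraphs being simple. This event has probability bounded away from zero \cite[Chapter~9]{JLR00}. So \eqref{eq-regular} still holds with high probability, and $\delta$ and $u$ can be taken arbitrarily small.

\subsection{Proof of Proposition~\ref{prop-quiet}}\label{sec-quiet}

Let $\mathcal I_k$ be the space of $\mathfrak G$-invariant functions in $\mathcal P_k$. We first find a small spanning set for it. An \emph{embedding} of a multigraph $H$ in $\omega$ consists of injections from the vertices of $H$ to $[n]$ and from the half-edges of $H$ to the stubs. They must respect incidence and send each edge to a pair of $\omega$. Let $\emb_H(\omega)$ be the number of embeddings, which is $1$ for the empty multigraph. A \emph{core} is a nonempty connected multigraph with all degrees at least two.

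\begin{lemma}\label{lem-leaves}
The space $\mathcal I_k$ is spanned by the functions $\emb_H$, where $H$ is a possibly empty disjoint union of cores with at most $k$ edges in total.
\end{lemma}

\begin{proof}
The average of $\mathbf 1\{S\subset\omega\}$ over $\mathfrak G$ is a multiple of $\emb_H$, where $H$ is the multigraph formed by $S$. So the functions $\emb_H$ with at most $k$ edges span $\mathcal I_k$. An isolated vertex only multiplies $\emb_H$ by a constant.

Suppose that $x$ is a leaf of $H$ with neighbor $y$, and let $H^-=H-x$. Given an embedding of $H^-$, choose an unused stub at the image of $y$. Its partner is also unused, and lies either at a new vertex or at the image of some vertex $y'$ of $H^-$. Therefore
\[
\big(\Delta-\deg_{H^-}(y)\big)\emb_{H^-}=\emb_H+\sum_{y'\in V(H^-)}\emb_{H/(x=y')}\,,
\]
where $H/(x=y')$ is obtained by identifying $x$ with $y'$. Every multigraph here other than $H$ has fewer vertices than $H$ and at most $k$ edges. Induction on the number of vertices completes the proof.
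\end{proof}

\begin{lemma}\label{lem-count}
Up to isomorphism, the number of cores with $k$ edges and $k-g$ vertices is at most
\[
\mathsf c(k,g)=\binom{k+g}{2g}\binom{k}{g+1}(2g+1)^{g+1}\,.
\]
\end{lemma}

\begin{proof}
Explore the core from one vertex, numbering the vertices as they are found. At each step, follow an unexplored half-edge at the lowest-numbered vertex that has one. The numbers $\deg(x)-2$ are nonnegative and sum to $2g$, so there are at most $\binom{k+g}{2g}$ degree sequences. Exactly $g+1$ of the $k$ steps end at a vertex that was already found. At any time the vertices found so far carry at most $2+\sum_x(\deg(x)-2)=2g+2$ unexplored half-edges. So each of these $g+1$ steps has at most $2g+1$ possible ends. The degree sequence, the times of these steps and their ends determine the core.
\end{proof}

By the assumption on $u$, we can choose constants $z\in(0,1)$ and $c>0$ with
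\begin{equation}\label{eq-constants}
e^{-2u}<z\,,\qquad \delta+\frac{\log\Delta}{c}<1\,,\qquad ze^{c\delta}<1\,.
\end{equation}
Put $\kappa=c/\log n$. A core with $k\le D$ edges and $k-g$ vertices is called \emph{sparse} if $g\le\kappa k$, and \emph{dense} otherwise. Let $\mathcal E\subset\Omega$ be the event that no dense core embeds in $\omega$.

\begin{lemma}\label{lem-sparse}
We have $\nu(\mathcal E)=1-o(1)$. Moreover, $\sum_Hz^{|E(H)|}=O(1)$, where the sum is over isomorphism classes of sparse cores.
\end{lemma}

\begin{proof}
All $o(1)$ terms below are uniform in $k$ and $g$. A dense core has $1\le g\le k\le D$ and $k<g/\kappa$. Hence
\[
\mathsf c(k,g)\le(3/\kappa)^{4g}(9D)^g\le n^{(\delta+o(1))g}\,.
\]
The expected number of embeddings of such a core is at most
\[
n^{k-g}\Delta^{2k}(N-2D)^{-k}=n^{-g}(\Delta+o(1))^k\le n^{(-1+\frac{\log\Delta}{c}+o(1))g}\,.
\]
For each $g$ there are at most $g/\kappa$ values of $k$. By \eqref{eq-constants}, the union bound over $g\ge1$ gives $\nu(\mathcal E^c)=o(1)$.

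If instead $g\le\kappa k$, the two binomial coefficients in $\mathsf c(k,g)$ have product at most $ke^{o(1)k}$, and $(2g+1)^{g+1}\le3k(3D)^{\kappa k}$. So there are at most $3k^3e^{(c\delta+o(1))k}$ sparse cores with $k$ edges. The second claim follows because $ze^{c\delta}<1$.
\end{proof}

We can now prove Proposition~\ref{prop-quiet}. For $k\le D$, let $\mathcal B_k$ be an orthonormal basis of $\mathcal I_k\cap\mathcal V_k$ consisting of eigenfunctions of $\mathcal L$. If $f\in\mathcal P_D$ and $\bar f$ is its average over $\mathfrak G$, then $\Eb_{\nu_{\omega,u}}f=(T_u\bar f)(\omega)$. Expand $\bar f$ in the bases $\mathcal B_k$. Since $D=o(N)$, Lemma~\ref{lem-spectrum} and the Cauchy--Schwarz inequality give
\[
\big|\Eb_{\nu_{\omega,u}}f\big|^2\le\Lambda(\omega)\|f\|_2^2\,,\qquad\text{where }\Lambda(\omega)=\sum_{k=0}^Dz^k\sum_{\psi\in\mathcal B_k}\psi(\omega)^2\,.
\]

Consider the Gram matrix $\big(\Eb_\nu[\mathbf 1_{\mathcal E}\psi\psi']\big)_{\psi,\psi'\in\mathcal B_k}$. It lies between $0$ and the identity, so its trace is at most its rank. Its rank is at most the dimension of the space of restrictions of $\mathcal I_k$ to $\mathcal E$. On $\mathcal E$, the function $\emb_H$ vanishes whenever $H$ has a dense component. By Lemma~\ref{lem-leaves}, the trace is therefore at most the number $M_k$ of disjoint unions of sparse cores with at most $k$ edges, up to isomorphism. It follows that
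\[
\Eb_\nu[\mathbf 1_{\mathcal E}\Lambda]\le\sum_{k\ge0}z^kM_k=\frac1{1-z}\prod_{H\text{ sparse core}}\frac1{1-z^{|E(H)|}}=O(1)\,,
\]
where the last step uses Lemma~\ref{lem-sparse}. By the same lemma and Markov's inequality, $\Lambda\le\log^2n$ with probability $1-o(1)$. \qed

\subsection{Proof of Proposition~\ref{prop-majorant}}\label{sec-majorant}

The main step is Lemma~\ref{lem-psd}, which approximates a smoothed positive semidefinite function by a positive semidefinite polynomial. It rests on two lemmas. The first adapts an argument of Mendel and Naor \cite{MN14} for the hypercube.

\begin{lemma}\label{lem-smoothing}
Let $f:\Omega\to\mathbb R^m$, $\theta\in(0,1]$ and $k\ge1$. There is $p:\Omega\to\mathbb R^m$ of degree at most $k$ such that
\[
\|T_\theta f-p\|_8\le\exp\Big(-k\big(\tfrac{\theta}{5\log N}\big)^4\Big)\|f\|_\infty\,.
\]
\end{lemma}

\begin{proof}
Assume $\|f\|_\infty=1$ and put $b=5\log N$. By duality it suffices to bound $|\varphi(\theta)|$, where $\varphi(z)=\Eb_\nu\langle T_zf,h\rangle$, the function $h$ has $\|h\|_{8/7}\le1$, and its entries are orthogonal to $\mathcal P_k$. The function $\varphi$ is entire.

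Let $|\arg z|\le\pi/8$, and consider the operators $T_{|z|\exp(4\mathrm iw\arg z)}$ for $0\le\Re w\le1$. They form a bounded analytic family. They are contractions of $L^\infty$ when $\Re w=0$, because the time is then positive. They are contractions of $L^2$ when $\Re w=1$, because the time then has nonnegative real part. Stein's interpolation theorem \cite{Stein56}, for functions with values in a Hilbert space, shows that the operator at $w=1/4$ is a contraction of $L^8$. This operator is $T_z$. Hence $|\varphi|\le1$ on the sector $|\arg z|\le\pi/8$.

The group $\mathfrak S_N$ is transitive on $\Omega$, and $\dim\mathcal V_j\le N^{2j}$. So $\|g\|_\infty\le N^j\|g\|_2$ for every $g$ with entries in $\mathcal V_j$. On the arc $|z|=b$ of the sector we have $\Re z\ge4\log N$. There Lemma~\ref{lem-spectrum} gives
\[
|\varphi(z)|\le\sum_{j>k}N^je^{-j\Re z/2}\le e^{-k}\,.
\]
On the two sides of the sector, $z^4$ is purely imaginary. Thus $\varphi(z)\exp(k(z/b)^4)$ has modulus at most one on the boundary of the truncated sector. The maximum principle at $z=\theta$ proves the lemma.
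\end{proof}

For a matrix-valued function $R$ and an eigenvalue $\gamma$ of $\mathcal L$, let $\sigma_R(\gamma)$ be the squared $L^2$ norm of the component of $R$ in the $\gamma$-eigenspace. Thus $\sum_\gamma\sigma_R(\gamma)=\Eb_\nu\tr(RR^\top)$.

\begin{lemma}\label{lem-split}
Let $R$ be a matrix-valued function on $\Omega$, let $\theta\in(0,1]$, and let $K\ge0$ be an integer. There is a matrix-valued function $R'$ with the same number of rows such that
\begin{enumerate}
\item[(i)] $R'R'^\top\preceq T_\theta(RR^\top)$;
\item[(ii)] $\sigma_{R'}(\gamma)=\Pr(\Poi(2\theta\gamma)\le K)\,\sigma_R(\gamma)$ for every $\gamma$;
\item[(iii)] $R'=T_\theta R''$ for some $R''$ with $\|R''\|_\infty^2\le eN^K\|R\|_\infty^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\nabla_\tau=\tau-I$. For scalar functions $f$ and $g$ we have
\[
-\mathcal L(fg)=-(\mathcal Lf)g-f\,\mathcal Lg+\frac1{2N}\sum_\tau(\nabla_\tau f)(\nabla_\tau g)\,.
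\]
The operators $\mathcal L\otimes I$, $I\otimes\mathcal L$ and $\sum_\tau\nabla_\tau\otimes\nabla_\tau$ commute. Exponentiating the identity therefore gives
\[
T_\theta(RR^\top)=\sum_{j\ge0}\ \sum_{\tau_1,\dots,\tau_j}(T_\theta R_{\tau_1\dots\tau_j})(T_\theta R_{\tau_1\dots\tau_j})^\top\,,\qquad R_{\tau_1\dots\tau_j}=\sqrt{\tfrac{(\theta/2N)^j}{j!}}\ \nabla_{\tau_1}\cdots\nabla_{\tau_j}R\,.
\]
Form $R''$ by placing the blocks $R_{\tau_1\dots\tau_j}$ with $j\le K$ side by side, and let $R'=T_\theta R''$. Then (i) holds.

If $g$ is in the $\gamma$-eigenspace, so is each $\nabla_\tau g$, and $\frac1{2N}\sum_\tau\|\nabla_\tau g\|_2^2=2\gamma\|g\|_2^2$. So the blocks of order $j$ contribute $e^{-2\theta\gamma}\frac{(2\theta\gamma)^j}{j!}\sigma_R(\gamma)$ to $\sigma_{R'}(\gamma)$. This proves (ii).

There are at most $N^2/2$ transpositions, and each $\nabla_\tau$ at most doubles the supremum norm. Hence $\|R''\|_\infty^2\le\sum_{j\le K}\frac{N^j}{j!}\|R\|_\infty^2$, which proves (iii).
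\end{proof}

\begin{lemma}\label{lem-psd}
Let $r$ and $t$ be as in Proposition~\ref{prop-majorant}. Let $F$ be a function on $\Omega$ whose values are symmetric matrices of size at most $r$, with $0\preceq F\preceq I$. There is a function $G\succeq0$ of degree $O(\log r\cdot\log^{11}N)$ such that $\|T_tF-G\|_4\le r^{-3}$.
\end{lemma}

\begin{proof}
Let $M=2^J$ be the least power of two with $2^M\ge r^4$. Then $M=O(\log r)$ and $J=O(\log N)$. Put $\eta=t/(2M)$ and $k=\lceil C'M\log^{11}N\rceil$, where $C'$ is a large absolute constant. Let $\mathsf{err}(\cdot)$ be the $L^4$ distance to the cone of positive semidefinite functions of degree at most $2k$. It is homogeneous and subadditive, and it does not increase under $T_\theta$ for $\theta\ge0$. For $F\succeq0$ define
\[
\Psi(F)=\Big(r\cdot\max_\omega\|F(\omega)\|_{\rm op}^3\cdot\Eb_\nu\tr F\Big)^{1/4}\,.
\]
Then $\Psi$ is homogeneous and $\|F\|_4\le\Psi(F)$. We prove by induction on the integer $i\ge0$ that
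\begin{equation}\label{eq-induction}
\mathsf{err}(T_{i\eta}F)\le2^{M-i}\Psi(F)+2^i8^{-M}\qquad\text{for all }0\preceq F\preceq I\,.
\end{equation}
At $i=2M$ the right side is at most $2^{1-M}\sqrt r<r^{-3}$, so this proves the lemma. For $i\le M$, the bound follows from $\|F\|_4\le\Psi(F)$. Let $i>M$. By homogeneity we may assume that $\max_\omega\|F(\omega)\|_{\rm op}=1$.

\emph{Step 1: a decomposition.} Put $R_0=T_\eta F$ and $F_0=R_0-R_0^2$. Let $\theta_0=\eta$, let $\theta_j=2^{j-1}\eta$ for $j\ge1$, and let $K_j=80j^22^j$ for $j\ge0$. For $1\le j\le J$, obtain $R_j$ from $R_{j-1}$ by Lemma~\ref{lem-split} with parameters $\theta_j$ and $K_j$, and set
\[
F_j=T_{\theta_j}(R_{j-1}R_{j-1}^\top)-R_jR_j^\top\,.
\]
All the functions $F_j$ and $R_jR_j^\top$ lie between $0$ and $I$. Since $\theta_0+\dots+\theta_j=2^j\eta$, we have
\begin{equation}\label{eq-decomposition}
T_{i\eta}F=\sum_{j=0}^JT_{(i-2^j)\eta}F_j+T_{(i-M)\eta}(R_JR_J^\top)\,.
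\end{equation}

\emph{Step 2: the remainders $F_j$ are small.} We have $F_0\preceq I/4$ and $\Eb_\nu\tr F_0\le\Eb_\nu\tr F$. Hence $\Psi(F_0)\le4^{-3/4}\Psi(F)$.

Now let $j\ge1$. We have $\sigma_{R_{j-1}}(\gamma)\le\Pr(\Poi(2\theta_{j-1}\gamma)\le K_{j-1})\,\sigma_F(\gamma)$. This follows from $K_0=0$ when $j=1$, and from Lemma~\ref{lem-split}(ii) when $j\ge2$. Also $\theta_j\le2\theta_{j-1}$ and $\sum_\gamma\sigma_F(\gamma)\le\Eb_\nu\tr F$. Using Lemma~\ref{lem-split}(ii) again, we obtain
\[
\Eb_\nu\tr F_j\le\sup_{x\ge0}\Big\{\Pr(\Poi(x)\le K_{j-1})\Pr(\Poi(2x)>K_j)\Big\}\,\Eb_\nu\tr F\,.
\]
Put $y=1/(5j)$. By Markov's inequality, the two probabilities are at most $(1-2y)^{-K_{j-1}}e^{-2xy}$ and $(1+y)^{-K_j}e^{2xy}$. The logarithm of their product is thus at most
\[
K_{j-1}(2y+4y^2)-K_j\big(y-\tfrac{y^2}2\big)\le80\cdot2^j\big(-jy+\tfrac52j^2y^2\big)=-8\cdot2^j\,.
\]
Therefore $\Psi(F_j)\le e^{-2\cdot2^j}\Psi(F)$.

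\emph{Step 3: the last square is close to the cone.} We have $\theta_J=t/4$. By Lemma~\ref{lem-split}(iii), $R_J=T_{t/4}R''$ with
\[
\|R''\|_\infty^2\le erN^{K_J}=\exp\big(O(M\log^3N)\big)\,.
\]
If $C'$ is large, Lemma~\ref{lem-smoothing} gives $P$ of degree at most $k$ with $\|R_J-P\|_8\le8^{-M-1}$. Since $R_J$ has operator norm at most one everywhere,
\[
\mathsf{err}(R_JR_J^\top)\le\|R_JR_J^\top-PP^\top\|_4\le2\|R_J-P\|_4+\|R_J-P\|_8^2\le8^{-M}\,.
\]

We now apply the induction hypothesis to each term of the sum in \eqref{eq-decomposition}. This gives
\[
\mathsf{err}(T_{i\eta}F)\le2^{M-i}\Psi(F)\Big(2\cdot4^{-3/4}+\sum_{j\ge1}(2e^{-2})^{2^j}\Big)+2^i8^{-M}\Big(\sum_{j\ge0}2^{-2^j}+2^{-i}\Big)\,.
\]
The first bracket is less than $0.8$ and the second is less than $0.9$. This proves \eqref{eq-induction}.
\end{proof}

We turn to the proof of Proposition~\ref{prop-majorant}. By convexity, the range of a matrix of maximal rank in $\mathcal W$ contains the range of every matrix in $\mathcal W$. After restricting to this range, we may assume that $\mathcal W$ contains a positive definite matrix. After a change of basis, we may also assume that $I$ maximizes the determinant on $\mathcal W$. The first-order condition says that the trace is constant on $\mathcal A$. It follows that $|W-I|\le r$ on $\mathcal W$. It also follows that affine functions on $\mathcal A$ are restrictions of linear ones. So the objective $\langle\mathsf G(\omega),X\rangle$, at the image $X$ of $W$, can be written as $\langle Y(\omega),W\rangle$ with $Y$ of degree at most one.

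The program is strictly feasible, so strong duality holds and the dual optimum is attained. That is, for each $\omega$ there is $F(\omega)\succeq0$ such that
\begin{equation}\label{eq-dual}
\langle Y(\omega)+F(\omega),W\rangle=\val(\omega)\qquad\text{for all }W\in\mathcal A\,.
\end{equation}
Taking $W=I$ shows that $\tr F\le\val\le N\le r$. Lemma~\ref{lem-psd}, applied to $F/r$, gives $G\succeq0$ of degree $O(\log r\cdot\log^{11}N)$ with $\|G-T_tF\|_4\le\beta$, where $\beta=r^{-2}$.

Let $\Pi$ be the orthogonal projection onto the linear space $\mathcal A-I$. Put $Z=T_tY+G$ and
\[
f=\tr Z+\frac r2\Big(\beta+\frac{|\Pi Z|^2}{\beta}\Big)\,.
\]
This function has the required degree. For every $W\in\mathcal W$, at every point of $\Omega$,
\[
\langle T_tY,W\rangle\le\langle Z,W\rangle=\tr Z+\langle\Pi Z,W-I\rangle\le\tr Z+r|\Pi Z|\le f\,.
\]
Finally, \eqref{eq-dual} says that $\Pi(Y+F)=0$ and $\tr(Y+F)=\val$. Hence $\Pi Z=\Pi(G-T_tF)$ and $\tr Z=T_t\val+\tr(G-T_tF)$. Therefore $\|f-T_t\val\|_2\le\sqrt r\,\beta+r\beta\le1$. \qed

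\subsection{Proof of Result~(2)}\label{sec-upper}

We show that a feasible point of large value preserves many long walks, and that this is impossible for independent graphs. Throughout this subsection,
\[
k=\lfloor n^\delta\rfloor\,,\qquad\ell=\Big\lfloor\big(1-\tfrac\delta2\big)\frac{\log n}{\log d}\Big\rfloor\,,\qquad h=\lfloor\ell/2\rfloor\,,\qquad C_1=2^{\lceil5/\delta\rceil}\,.
\]
Call a graph \emph{tame} if every ball of radius $j\le\ell$ has at most $d^j\log^3n$ vertices, and any two vertices are joined by at most $C_1$ paths of length at most $h$. Subgraphs of tame graphs are tame. Let $A'$ be obtained from $A$ by deleting every edge that touches a vertex of degree greater than $2d$ or lies on a cycle of length at most $h+1$.

\begin{lemma}\label{lem-tame}
With $\Qb$-probability $1-o(1)$, both $A$ and $B$ are tame and $|E(A)|-|E(A')|\le n$.
\end{lemma}

\begin{proof}
Run a breadth-first search from a fixed vertex, and put $b_j=d^j\log^2n\prod_{0\le i<j}(1+2^{-i})$. If generation $j$ has at most $b_j$ vertices, the size of the next one is dominated by a binomial variable with mean at most $db_j$. By Chernoff's bound it exceeds $b_{j+1}$ with probability at most $\exp(-4^{-j}db_j/3)\le\exp(-\log^2n)$. This proves the bound on balls.

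Condition on the search tree up to depth $h$, and assume that it has at most $d^h\log^3n$ vertices. The number of further edges among these vertices is dominated by a binomial variable with mean $n^{-\delta/2+o(1)}$. So it is less than $\lceil5/\delta\rceil$ with probability $1-o(n^{-2})$. The cycle space of the ball over $\mathbb F_2$ then has at most $C_1$ elements. Two paths with the same ends differ by an element of this space, which proves the bound on paths.

The expected number of edges on cycles of length at most $h+1$ is $O(d^{h+1})=o(n)$. Finally, $\frac1n\sum_i\deg(i)\mathbf 1\{\deg(i)>2d\}$ converges in probability to $\Eb[\xi\mathbf 1\{\xi>2d\}]$ with $\xi\sim\Poi(d)$. This limit is below $1/2$ when $d\ge d_0$.
\end{proof}

Let $\mu$ be a feasible point of the linear program. We say that $\phi$ \emph{keeps} an edge $(i,j)$ of $A'$ if $B_{\phi(i),\phi(j)}=1$. For a walk $w$ in $A'$ of length at most $\ell$, let $p(w)$ be the $\mu$-probability that all its edges are kept. Define
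\[
\bar d=\frac2n\sum_{e\in E(A')}p(e)\,,\qquad\Sigma=\sum_wp(w)\,,
\]
where the second sum is over non-backtracking walks in $A'$ of length between $0$ and $\ell$. Note that $\bar d\le2d$.

\begin{lemma}\label{lem-many-walks}
If $\bar d\ge2\log d+4$, then $\Sigma\ge n(\bar d-2\log d-4)^\ell$.
\end{lemma}

\begin{proof}
For a walk $w=(w_0,\dots,w_\ell)$ in $A'$, let $S(w)$ consist of its vertices and their neighbors in $A'$. This set has $O(\log n)\le k$ elements. Write $\deg_\phi(x)$ for the number of kept edges at $x$. To each pair $(w,\phi)$, where $\phi:S(w)\to[n]$ keeps all edges of $w$, assign the weight
\[
\mathbf P(w,\phi)=\frac{\mu_{S(w)}(\phi)}{\bar dn}\prod_{j=1}^{\ell-1}\frac1{\deg_\phi(w_j)}\,.
\]
If we sum over the last vertex, the kept continuations cancel the last factor of the product. By consistency of $\mu$, we get the same formula for walks that are one step shorter. The same is true for the first vertex. For walks of length one the total weight is $1$. So $\mathbf P$ is a probability measure, and for $1\le j\le\ell-1$,
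\[
\mathbf P\big(w_j=x,\ \deg_\phi(w_j)=q\big)=\frac{q}{\bar dn}\,\mu\big(\deg_\phi(x)=q\big)\,.
\]
It follows that $\mathbf E[1/\deg_\phi(w_j)]\le1/\bar d$. By convexity of $q\log q$, also $\mathbf E\log\deg_\phi(w_j)\ge\log\bar d$.

Reduce $w$ to a non-backtracking walk by reading it from left to right and erasing reversals as they occur. Call a step a \emph{return} if it erases an earlier step, and let $\mathsf{ret}(w)$ be the number of returns. Given $w_0,\dots,w_j$ and the values of $\phi$ on these vertices and their neighbors, the next step is uniform among the kept edges at $w_j$. At most one of these choices is a return. Hence $\mathbf E\,\mathsf{ret}(w)\le\ell/\bar d$. By Jensen's inequality, summing over all walks of length $\ell$,
\[
\sum_wp(w)d^{-2\mathsf{ret}(w)}=\bar dn\,\mathbf E\Big[d^{-2\mathsf{ret}(w)}\prod_{j=1}^{\ell-1}\deg_\phi(w_j)\Big]\ge n\big(\bar d\,d^{-2/\bar d}\big)^\ell\ge n(\bar d-2\log d)^\ell\,.
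\]

A walk with $j$ returns is determined by its reduction $w'$, the times of the returns, and the directions of the $j$ steps that they erase. Thus at most $\binom\ell j(2d)^j$ such walks reduce to a given $w'$, and each of them has $p(w)\le p(w')$. So the left side above is at most $(1+2/d)^\ell\,\Sigma$. The lemma follows because $\bar d\le2d$.
\end{proof}

\begin{lemma}\label{lem-few-walks}
With $\Qb$-probability $1-o(1)$, every feasible $\mu$ satisfies $\Sigma\le n^{2-\delta+o(1)}$.
\end{lemma}

\begin{proof}
Choose a uniform set $S\subset[n]$ of size $k$, and independently mark each edge of $A$ with probability $1/\ell$. Let $A_0$ be the graph of unmarked edges. For a map $\phi:S\to[n]$, put
\[
\Gamma_\phi=\big\{(i,j)\in S^2:\dist_B(\phi(i),\phi(j))\le\ell\big\}\,.
\]
Let $Z(\phi)$ be the number of walks whose ordered pair of ends lies in $\Gamma_\phi$ and which consist of a path in $A_0$ of length at most $h$, one marked edge, and another path in $A_0$ of length at most $h$.

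We first bound $Z(\phi)$ for all $\phi$ at once. Condition on $(A_0,B,S)$, and assume that $A_0$ is tame. The pairs outside $A_0$ are marked edges independently, each with probability at most $d/n$. The variable $Z(\phi)$ is a linear combination of their indicators with nonnegative coefficients. Each coefficient is at most $b=2C_1^2L^2$, where $L\ge1$ is the largest number of points of $S$ in an $A_0$-ball of radius $h$. The conditional mean of $Z(\phi)$ is at most $\varepsilon|\Gamma_\phi|$, where
\[
\varepsilon=\frac dn\big(C_1d^h\log^3n\big)^2=n^{-\delta/2+o(1)}\,.
\]
Since $e^x\le1+2x$ on $[0,1]$, the conditional mean of $\exp\big((Z(\phi)-2\varepsilon|\Gamma_\phi|)/b\big)$ is at most one. There are $n^k$ maps $\phi$. So by Jensen's inequality, the variable
\[
Y=\max_\phi\big(Z(\phi)-2\varepsilon|\Gamma_\phi|\big)_+
\]
has conditional mean at most $b\log(1+n^k)$.

Now average over $S$. The expected number of points of $S$ in a given $A_0$-ball of radius $h$ is at most $n^{3\delta/4-1/2+o(1)}\le1$. Hence $\Pr(L\ge j\mid A_0)\le n/j!$, and $\Eb[L^2\mid A_0]=O(\log^2n)$. Since $A_0$ is tame whenever $A$ is, we get $\Eb[Y\mathbf 1\{A\text{ is tame}\}]\le n^{\delta+o(1)}$. By Markov's inequality and Lemma~\ref{lem-tame}, with high probability $A$ and $B$ are tame and
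\[
\Eb[Y\mid A,B]\le n^{\delta+o(1)}\,.
\]

Fix such a pair $(A,B)$ and any feasible $\mu$. Sample $S$ and the marks, and then sample $\phi$ from $\mu_S$. By \eqref{eq-onto} and the tameness of $B$, for each $i$ we have
\[
\sum_{j\in[n]}\mu\big(\dist_B(\phi(i),\phi(j))\le\ell\big)\le d^\ell\log^3n\,.
\]
Thus $\Eb|\Gamma_\phi|\le k+\frac{k^2}nd^\ell\log^3n=n^{3\delta/2+o(1)}$, and so
\begin{equation}\label{eq-Z-upper}
\Eb Z(\phi)\le\Eb Y+2\varepsilon\,\Eb|\Gamma_\phi|\le n^{\delta+o(1)}\,.
\end{equation}

On the other hand, let $w$ be a non-backtracking walk in $A'$ of length $q\in[1,\ell]$. Its $\lceil q/2\rceil$-th edge splits it into two parts of length at most $h$. The graph $A'$ has no cycle of length at most $h+1$, so each part together with the middle edge is a path. With probability at least $1/(3\ell)$, the middle edge is marked and the other edges are not. Independently, both ends lie in $S$ with probability at least $k(k-1)/n^2$. Given these events, the ends form a pair in $\Gamma_\phi$ with probability at least $p(w)$. Indeed, a map that keeps $w$ sends its ends to within distance $\ell$ in $B$, and the measures $\mu_S$ are consistent. Summing over $w$ gives
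\[
\Eb Z(\phi)\ge\frac{k(k-1)}{3\ell n^2}(\Sigma-n)\,.
\]
Together with \eqref{eq-Z-upper}, this proves the lemma.
\end{proof}

Apply Lemmas~\ref{lem-many-walks} and~\ref{lem-few-walks} to an optimal $\mu$. With high probability, $(\bar d-2\log d-4)_+^\ell\le n^{1-\delta+o(1)}$. By the choice of $\ell$, this gives
\[
\bar d\le d^{\frac{1-\delta}{1-\delta/2}}+2\log d+5=d^{1-\frac{\delta}{2-\delta}}+2\log d+5\,.
\]
By Lemma~\ref{lem-tame}, we also have $\LP_k(A,B)\le(\bar d+2)n/2$ with high probability. This proves Result~(2) and completes the proof of Theorem~\ref{MAIN-THM}. \qed

\end{document}
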